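\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\widehat{\mathrm{ch}}}
\newcommand{\cone}{\widehat{c}_1}
\newcommand{\adeg}{\widehat{\deg}\,}
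\newcommand{\tV}{\widetilde{V}}
\newcommand{\bX}{\overline{X}}

\title[The theta operator mod $p$]{The theta operator mod $p$:\\ a lift to characteristic $0$ and consequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the image of the theta operator on modular forms mod $p$ is the special fiber of a vector bundle which, in characteristic $0$, is flat and unitary of cuspidal type. The theta operator lifts to a differential operator defined on the whole modular curve, and the non-ordinary forms of weight at most $p+1$ become forms of weight one.

We compute the arithmetic Chern character of the bundle and apply the arithmetic Riemann--Roch theorem. It follows that, for fixed level and $p\to\infty$, the kernel of $U_p$ occupies at most $1/6+o(1)$ of the forms of weight at most $p+1$. In particular, $U_p$ has rank at least $2/3-o(1)$ of the total dimension in the weights up to $(p+1)/2$, where theta cycles give no information. We deduce bounds for the $a$-number of the Igusa curve and for the number of odd two-dimensional mod $p$ Galois representations that are irreducible at $p$.
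\end{abstract}

\maketitle

\section{Introduction}

Let $N\geq 1$ be an integer and let $p>12N$ be a prime. The subject of this paper is the image of the theta operator on mod $p$ modular forms of level $\Gamma_1(N)$. In low weight, this image detects the Galois representations that are irreducible at $p$. We lift it to characteristic $0$, where its size can be estimated by Arakelov theory.

\subsection{Context: theta cycles and non-ordinary forms}

Put $\FF=\overline{\FF}_p$, and let $M_k$ be the space of modular forms of weight $k$ on $\Gamma_1(N)$ over $\FF$. On $q$-expansions,
\[
\theta\Big(\sum c_nq^n\Big)=\sum nc_nq^n,\qquad U_p\Big(\sum c_nq^n\Big)=\sum c_{pn}q^n .
\]
We call a form \emph{depleted} if $U_p$ kills it. This happens exactly when its $q$-expansion lies in the image of $\theta$.

After multiplication by the Hasse invariant, $\theta$ becomes an operator $\Theta\colon M_k\to M_{k+p+1}$ \cite{Katz}. Eischen, Flander, Ghitza, Mantovan and McAndrew \cite{EFGMM} constructed such operators on Shimura varieties of types A and C, and showed that they twist Galois representations by powers of the cyclotomic character; see \cite{EM,Ortiz} for later extensions. Two points in \cite{EFGMM} motivate our work.
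\begin{enumerate}
\item By a theorem of Chen and Kiming \cite{CK}, the $p$-adic operator $\theta$ does not continue to the whole modular curve over $\ZZ_p$ \cite[\S1.3]{EFGMM}.
\item For applications to Galois representations, one needs to understand the image of the theta operators \cite[\S5.2]{EFGMM}.
\end{enumerate}

Already for $\GL_2$, little is known about the size of this image in the weights $2\leq k\leq p+1$, which contain a twist of every eigensystem. Put
\[
a_k=\dim\ker(U_p\mid M_k),\qquad d=\tfrac1{24}[\SL_2(\ZZ):\Gamma_1(N)],
\]
so that $\sum_{k\leq K}\dim M_k=dK^2/2+O_N(K)$. By theorems of Deligne and Fontaine, a cuspidal eigenform in this range is killed by $U_p$ if and only if its Galois representation is irreducible at $p$. The same condition decides the shape of its theta cycle \cite[Theorems 2.5, 2.6 and Proposition 3.3]{Edixhoven}.

Such \emph{non-ordinary} forms should be rare. Centeleghe's conjectural answer \cite{Centeleghe} to a question of Khare \cite[\S8]{Khare} predicts that almost all level one representations are wildly ramified at $p$. The computations in \cite{Gouvea,Centeleghe,CG} support this. The published upper bounds that we know of are the following.
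\begin{itemize}
\item \textbf{Theta cycles.} These give $a_k=a_{p+3-k}$ \cite{Jochnowitz,Edixhoven}, and so $\sum a_k\leq(\frac12+o(1))\sum\dim M_k$. They place no restriction on $a_k$ for $k\leq (p+3)/2$.
\item \textbf{Cartier operators.} The operator $U_p$ is the Cartier operator of an Igusa curve. A curve of genus $g$ whose Cartier operator has rank $m$ satisfies $g\leq (m+1)p(p-1)/2+pm$ \cite{Re}. Here $g$ has order $p^2$, so this does not even force $m$ to grow.
\end{itemize}

\subsection{Lifting the image of theta}

The obstruction in (1) disappears if one changes the characteristic $0$ sheaf. Let $D=\FF_{p^2}$, and let $\rho$ be the Weil representation of $\SL_2(\FF_p)$ attached to the norm form of $D$, with basis $(e_\lambda)_{\lambda\in D}$. In Section~\ref{sec:lift} we construct an integral model $V$ of the flat bundle defined by $\rho$. Over the Witt vectors $W=W(\FF)$, the norm one elements of $D$ cut out summands $V_k$ of rank $p-1$, for $2\leq k\leq p+1$. Let $M_m(V_k,R)$ denote the forms of weight $m$ on $\Gamma_1(N)$ with values in $V_k$, over $R=W$ or $\FF$. For $g=\sum c_nq^n$ and $c\in\FF_p$, put
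\[
g[c]=\sum_{n\equiv c\ (p)}c_nq^{n/p},\qquad
\Psi_k(g)=\sum_{\lambda\in D^\times}\lambda^{1-k}\,g[\Nm\lambda]\,e_\lambda .
\]
Let $\partial=q\frac{d}{dq}-\frac m{12}E_2$ be the Serre derivative in weight $m$.

\begin{mainthm}[A lift of the theta operator]\label{thmA}
Let $2\leq k\leq p+1$ and $m\in\ZZ$.
\begin{enumerate}
\item The map $\Psi_k$ is an isomorphism
\[
\{g\in M_{k+p(m-1)}: U_pg=0\}\ \xrightarrow{\ \sim\ }\ M_m(V_k,\FF).
\]
In particular, $\ker(U_p\mid M_k)\cong M_1(V_k,\FF)$.
\item If $m\geq3$, then reduction $M_m(V_k,W)\to M_m(V_k,\FF)$ is surjective.
\item The operator $p\partial$ maps $M_m(V_k,W)$ to $M_{m+2}(V_k,W)$, and its reduction sends $\Psi_k(g)$ to $\Psi_k(\theta g)$.
\end{enumerate}
\end{mainthm}

A weight one form mod $p$ either lifts or contributes torsion to coherent cohomology over $\ZZ$. Bounding that torsion gives our main result.

\begin{mainthm}[The corank of $U_p$]\label{thmB}
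For fixed $N$,
\[
\sum_{k=2}^{p+1}a_k\ \leq\ \frac{d\,p^2}{12}+O_N\Big(\frac{p^2}{\log p}\Big)
=\Big(\frac16+O_N\Big(\frac1{\log p}\Big)\Big)\sum_{k=2}^{p+1}\dim M_k .
\]
\end{mainthm}

\begin{maincor}\label{corC}
Fix $N$ and let $p\to\infty$.
\begin{enumerate}
\item The rank of $U_p$ on $\bigoplus_{2\leq k\leq(p+1)/2}M_k$ is at least $\frac23-o(1)$ times the dimension.
\item If $N\geq5$, the $a$-number of the Igusa curve of level $p$ over $X_1(N)$ is at most $\frac16+o(1)$ times its genus.
\item There are at most $(d/24+o(1))p^3$ isomorphism classes of continuous odd representations $\operatorname{Gal}(\overline\QQ/\QQ)\to\GL_2(\FF)$ that have prime-to-$p$ conductor dividing $N$ and are irreducible on a decomposition group at $p$.
\end{enumerate}
\end{maincor}

For $N=1$ the last bound is $(1+o(1))p^3/576$. The conjectured number of all odd irreducible representations unramified outside $p$ is $(1+o(1))p^3/48$.

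\begin{rmk}
The constant comes from the formula $\ch_2(V)=-\frac1{12}p^2\deg(\omega)\log p+O(p^2)$. We prove it by identifying $\End V$ with the distribution algebra of $E[p]\times E[p]$, where $E$ is the universal elliptic curve. It then reduces to a count of collinear triples in $\FF_p^2$. The bundle $V$ is a relative of the bundles of theta functions on abelian schemes, whose Arakelov theory is studied in \cite{Bost,MR}. The semistability argument in Lemma~\ref{slopes} is Bost's.
\end{rmk}

\subsection{Limits of the method}

We expect $\sum a_k=o(p^2)$, and we do not prove this. Our argument bounds the $p$-part of a torsion group by an estimate that allows for torsion at all primes. In this respect it follows the classical bound for the index of irregularity of $p$ by the size of the relative class number of $\QQ(\zeta_p)$. Theorem~\ref{thmB} concerns the kernel of $U_p$, and does not bound its generalized kernel. We treat only the group $\GL_2$ over $\QQ$.

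\subsection{Organization}

Section~\ref{sec:back} collects facts about modular curves, theta series and arithmetic surfaces. Section~\ref{sec:lift} constructs $V$ and proves Theorem~\ref{thmA}. Section~\ref{sec:chern} computes the arithmetic Chern character of $V$. Section~\ref{sec:appl} proves Theorem~\ref{thmB} and Corollary~\ref{corC}.

\section{Background and conventions}\label{sec:back}

Put $M=12N$ and $e(x)=e^{2\pi ix}$. Implied constants may depend on $N$ and on auxiliary choices made independently of $p$. We fix an embedding $\overline\QQ\to\overline\QQ_p$, and we regard $D$ as a subfield of the residue field $\FF$.

\subsection{Modular curves}\label{curves}

The references for this subsection are \cite[Chapters 5, 10, 12, 13]{KM} and, at the cusps, \cite{Conrad}.

For a multiple $n$ of $M$, let $\cX(n)$ be the compactified moduli scheme of elliptic curves with a Drinfeld basis of the $n$-torsion. It is regular, projective and flat over $\ZZ[\zeta_n]$. Away from $n$ it is smooth with geometrically connected fibers. Its function field consists of the modular functions of level $n$ with coefficients in $\QQ(\zeta_n)$. Its cusps are disjoint, with completions $\ZZ[\zeta_n][[q^{1/n}]]$. It carries a generalized elliptic curve $E$ with a Drinfeld basis, and a Hodge bundle $\omega$ compatible with change of level.

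Put $X=\cX(M)$ and $Y=\cX(Mp)$, and let $d_M=|\GL_2(\ZZ/M)|/24$ be the degree of $\omega$ on $X_\QQ$. The finite flat map $\pi\colon Y\to X$ is the quotient by $\GL_2(\FF_p)$. This group is generated by $\SL_2(\FF_p)=\Gamma(M)/\Gamma(Mp)$ and by $\operatorname{Gal}(\QQ(\zeta_{Mp})/\QQ(\zeta_M))$ acting on coefficients.

For a column vector $v=(\beta,\alpha)\in\FF_p^2$, let $P_v\in E[p](Y)$ be the point $(\beta-\alpha\tau)/p$. Then $E[p]=\sum_v[P_v]$ as Cartier divisors. For $v\neq0$, the divisor $Z_v=\{P_v=0\}$ on $Y$ depends only on the line through $v$. Over each prime of $\ZZ[\zeta_M]$ above $p$, the supports of these $p+1$ divisors are the $p+1$ components of the fiber. The group $\SL_2(\FF_p)$ permutes them transitively, so their sum is a rational combination of fibers. If $v$ and $w$ are independent, then $Z_v\cap Z_w$ maps isomorphically onto the reduced supersingular locus of $X_{\FF_p}$, which has degree $(p-1)d_M$. Hence
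\begin{equation}\label{inters}
Z_v\cdot Z_w=\sigma,\qquad Z_v^2=-p\sigma,\qquad\text{where }\sigma=(p-1)d_M\log p .
\end{equation}

Let $\bX=X\otimes_{\ZZ[\zeta_M]}\FF$, and let $I$ be the component over $\bX$ of the fiber of $Y$ that contains $\infty$. It is an Igusa curve with Tate parameter $q^{1/p}$ \cite[Theorem 13.7.6]{KM}. Let $I^\circ$ be the complement of its supersingular points. On $I^\circ$, the bundle $\omega$ is trivialized by a section with expansion $1$, and, as in \cite[Proposition 2.2]{Gross},
\begin{equation}\label{igusa}
\cO(I^\circ)=\operatorname{span}\{h(q^{1/p}): h\text{ a modular form over $\FF$ of level }M\}.
\end{equation}

The space $M_k$ consists of the $\Gamma_1(N)$-invariant sections of $\omega^k$ on $\bX$. The Hasse invariant $A$ has simple zeros at the supersingular points, where $E_{p+1}$ does not vanish. In weight $w$ one has $\Theta g=A\,\partial g+\frac w{12}E_{p+1}g$. Therefore \cite{Katz}:
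\begin{equation}\label{katz}
\text{if $p\nmid w$ and $g$ has no supersingular zero, then $\Theta g$ has none.}
\end{equation}
On $X_1(n)_\FF$ with $p\nmid n$ and $n\geq 5$, pullback by relative Frobenius is $h\mapsto h(q^p)$. It multiplies weights and orders of vanishing by $p$, and it permutes the supersingular points. The function field has degree $p$ over its image.

\subsection{The Weil representation}

Put $Q(\lambda)=\Nm(\lambda)/p$ and $B(\lambda,\mu)=\operatorname{Tr}(\lambda\mu^p)/p$, with values in $\QQ/\ZZ$. With $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, the Weil representation is
\[
\rho(T)e_\lambda=e(Q(\lambda))e_\lambda,\qquad
\rho(S)e_\lambda=-\frac1p\sum_{\mu\in D}e(-B(\lambda,\mu))e_\mu .
\]
It is unitary and factors through $\SL_2(\FF_p)$. Its irreducible constituents have dimension at least $(p-1)/2$ and multiplicity at most $2$ \cite[\S4.1]{Bump}. It extends to a semilinear action of $\GL_2(\FF_p)$ on $\bigoplus_\lambda\ZZ[\zeta_p,1/p]e_\lambda$, in which the coefficient automorphisms fix each $e_\lambda$ \cite{McGraw}. Since $\SL_2(\FF_p)$ is perfect, every subrepresentation of $\rho$ has trivial determinant.

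A form $F=\sum F_\lambda e_\lambda$ has \emph{type $\rho$} and weight $m$ on a group $\Gamma$ of level prime to $p$ if $F|_m\gamma=\rho(\gamma)F$ for $\gamma\in\Gamma$. Its \emph{expansions at the cusps} are the $q$-expansions of the forms $F|_m\gamma$ with $\gamma\in\Gamma(p)$.

Call a prime $u\nmid M$ \emph{auxiliary} if $u\equiv-1\pmod{24}$ and $-u$ is not a square mod $p$. There are infinitely many such primes. For such $u$, the form $\vartheta=\eta(\tau)\eta(u\tau)$ has weight one on $\Gamma_1(u)$. Its reduction mod $p$ vanishes only at cusps, since $\vartheta^{24}=\Delta(\tau)\Delta(u\tau)$.

\begin{lem}\label{theta}
Let $u$ be auxiliary. For $0\leq a,b\leq p-1$ there is a holomorphic form $G_{a,b}$ of type $\rho$ and weight $1+a+b$ on $\Gamma_1(u)$, with $p$-integral expansions at all cusps. Its expansion at $\infty$ has coefficients in $\ZZ[\sqrt{-u},1/6]$ and satisfies
\[
G_{a,b}\equiv\sum_{\lambda\in D}\lambda^{a+pb}\,\vartheta_\lambda\,e_\lambda\pmod p .
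\]
Here $0^0=1$. The series $\vartheta_\lambda$ are independent of $(a,b)$ and nonzero mod $p$, and $\sum_{\Nm\lambda=c}\vartheta_\lambda=\vartheta[c]$.
\end{lem}

\begin{proof}
We have $\ZZ[\sqrt{-u}]/p=D$. Choose $z_0\in\ZZ[\sqrt{-u}]$ of norm congruent to $1/24$ mod $p$. Put $z=z_0(x+y\sqrt{-u})$, and let $\lambda(x,y)\in D$ be its reduction. Let $\chi=\left(\frac{12}{\cdot}\right)$. For $P=z^n$ or $\bar z^n$, set
\[
G_P=\frac14\sum_{x,y\in\ZZ}\chi(x)\chi(y)P(x,y)\,q^{(x^2+uy^2)/24p}\,e_{\lambda(x,y)} .
\]
The polynomial $P$ is harmonic for the form $(x^2+uy^2)/24p$, which is integral on $12p\ZZ^2$. The vector-valued theta series of this lattice has weight $1+n$ and transforms by the Weil representation of its discriminant form \cite[Theorem 4.1]{Borcherds}. That representation is the tensor product of $\rho$, a factor on $(\ZZ/12)^2$, and a factor on $\ZZ/u$. We obtain $G_P$ by pairing the last two factors with $\chi\otimes\chi$ and with $e_0$.

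The vector $e_0$ is fixed by $\Gamma_1(u)$. The vector $\chi\otimes\chi$ is an eigenvector for $S$, because $\chi$ is real and primitive. It is fixed by $T$, because $24\mid 1+u$. So it is fixed by $\SL_2(\ZZ)$. Thus $G_P$ has type $\rho$ on $\Gamma_1(u)$. Its expansions are $p$-integral because the matrices of the factor on $\ZZ/u$ are.

Let $\vartheta_\lambda$ be the components of $G_1$. Each is a product of two unary theta series, with leading coefficient $\pm1$ times a power of $2$. The last assertion follows from $\eta=\frac12\sum\chi(x)q^{x^2/24}$.

The operator $p\partial$ preserves the type and the $p$-integrality of all expansions. Modulo $p$, it multiplies the $\lambda$-component at $\infty$ by $\Nm\lambda=\lambda^{1+p}$. Take $G_{a,b}=(p\partial)^bG_{z^{a-b}}$ if $a\geq b$, and $G_{a,b}=(p\partial)^aG_{\bar z^{b-a}}$ otherwise.
\end{proof}

\subsection{Arithmetic surfaces}

We use the arithmetic characteristic classes of \cite{GS90} on a regular projective arithmetic surface $\mathcal S$. We identify a class of codimension two with its degree. For a euclidean lattice, $\adeg$ is minus the logarithm of the covolume.

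Fix a K\"ahler metric on $\mathcal S(\CC)$. The arithmetic Riemann--Roch theorem \cite{Deligne,GS92} provides a class $\widehat K$ and a constant $c_0$ with the following property. For every hermitian vector bundle $\cE$ with $H^1(\mathcal S,\cE)$ finite,
\begin{equation}\label{ARR}
\adeg H^0(\cE)-\log\#H^1(\cE)-\tfrac12\zeta_\cE'(0)
=\ch_2(\cE)-\tfrac12\cone(\cE)\cdot\widehat K+c_0\rk\cE .
\end{equation}
Here $H^0(\cE)$ carries the $L^2$-norm, and $\zeta_\cE$ is the zeta function of the nonzero spectrum of $\bar\partial^*\bar\partial$.

We also need the fact that modifying a bundle has a local effect on $\ch$.

\begin{lem}\label{local}
For $i=1,2$, let $\cE_i'\subset\cE_i$ be hermitian bundles that agree outside a closed subset $Z$. Let $\Omega\supset Z(\CC)$ be open in $\mathcal S(\CC)$, and suppose that the two inclusions are isometries outside a compact subset of $\Omega$. Suppose also that the pairs $(\cE_1,\cE_1')$ and $(\cE_2,\cE_2')$ are isomorphic over a Zariski open set containing $Z$ and $\Omega$, isometrically over $\Omega$. Then
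\[
\ch(\cE_1)-\ch(\cE_1')=\ch(\cE_2)-\ch(\cE_2').
\]
\end{lem}

\begin{proof}
Let $\mathcal P$ be the fiber product of $\cE_1$ and $\cE_2$ over $\cE_1/\cE_1'\cong\cE_2/\cE_2'$. There are exact sequences
\[
0\to\cE_1'\to\mathcal P\to\cE_2\to0,\qquad 0\to\cE_2'\to\mathcal P\to\cE_1\to0 .
\]
Give $\mathcal P$ a metric that is invariant over $\Omega$ under the exchange of the two factors, and that is the direct sum metric outside a compact subset of $\Omega$. The two sequences are then isometric over $\Omega$, and orthogonally split outside a compact subset of $\Omega$. Their Bott--Chern forms are given by local formulas that vanish on split sequences, so they are equal.
\end{proof}

\section{Lifting the theta operator}\label{sec:lift}

\subsection{An integral model for forms of type $\rho$}

Let $Y^\infty\subset Y$ be the complement of those components of the fiber at $p$ that do not meet the cusp $\infty$. Its translates under $\SL_2(\FF_p)$ cover all of $Y$ except the supersingular points in characteristic $p$.

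\begin{prop}\label{bundle}
There is a $\GL_2(\ZZ/M)$-equivariant vector bundle $V$ of rank $p^2$ on $X$, whose rational sections are the modular functions of type $\rho$ on $\Gamma(M)$ with coefficients in $\QQ(\zeta_M)$. There is also a $\GL_2(\ZZ/Mp)$-equivariant vector bundle $\tV\supset\pi^*V$ on $Y$, equal to $\pi^*V$ away from the cusps. They satisfy:
\begin{enumerate}
\item the $e_\lambda$ are a basis of $\tV$ over $Y^\infty$;
\item near $\infty$ we have $\pi^*V=\bigoplus_\lambda\cO(-n_\lambda\infty)e_\lambda$, where $0\leq n_\lambda<p$ and $n_\lambda\equiv M\Nm\lambda\pmod p$.
\end{enumerate}
\end{prop}

\begin{proof}
Over $\ZZ[1/p]$, let $\tV=\bigoplus\cO_Ye_\lambda$ with its semilinear action of $\GL_2(\FF_p)$, and let $V$ be the sheaf of invariants in $\pi_*\tV$. Here $\pi$ is \'etale away from the cusps, and the inertia group at $\infty$ is generated by $T^M$. This gives all the assertions over $\ZZ[1/p]$. Reflexive sheaves on regular surfaces are locally free and are determined in codimension one. So it remains to treat the generic points of the fiber at $p$.

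Let $R$ be the semilocal ring of $X$ at these points. It consists of the functions with $p$-integral expansion at one cusp, or equivalently at all cusps. Define $V_R$ to be the module of rational sections with $p$-integral expansion at $\infty$. For an auxiliary prime $u$, define $R'$ and $V_{R'}$ in the same way at level $Mu$.

The $p^2$ sections $G_{a,b}/\vartheta^{1+a+b}$ lie in $V_{R'}$. The determinant of their components is a scalar modular function. By Lemma~\ref{theta}, its reduction is a nonzero Vandermonde determinant times $\prod\vartheta_\lambda$, divided by a power of $\vartheta$. So it is a unit of $R'$. By Cramer's rule, these sections are a basis of $V_{R'}$.

Since the basis is integral at all cusps, $V_{R'}$ is stable under $\GL_2(\ZZ/Mu)$. The extension $R'/R$ is finite \'etale and Galois, so $V_{R'}=R'\otimes_RV_R$. Hence $V_R$ is free of rank $p^2$ and stable under $\GL_2(\ZZ/M)$. The components of a basis form an invertible matrix at the generic points of the special fiber of $Y^\infty$. We extend $V$ by $V_R$ and $\tV$ by $\pi^*V_R$. Then (1) and (2) hold in codimension one, and therefore everywhere.
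\end{proof}

By (2), the completion of $V$ along a cusp has the basis $q^{n_\lambda/Mp}e_\lambda$.

The isometries of $D$ act on $V$ by permuting the $e_\lambda$. Over $X\otimes_{\ZZ[\zeta_M]}W$, and for $2\leq k\leq p+1$, let $V_k$ be the direct summand defined by
\[
F_{\xi\lambda}=[\xi]^{1-k}F_\lambda\qquad(\Nm\xi=1),
\]
where brackets denote Teichm\"uller lifts. Over $Y^\infty$, the corresponding summand of $\tV$ has the basis
\[
\varepsilon_c=\sum_{\Nm\lambda=c}[\lambda]^{1-k}e_\lambda\qquad(c\in\FF_p^\times).
\]
The wedge of the $\varepsilon_c$ is invariant under $\GL_2(\FF_p)$. It therefore generates $\det V_k$ away from the cusps, first in codimension one and then everywhere.

We let $M_m(V_k,R)$ be the module of $\Gamma_1(N)$-invariant sections of $V_k\otimes\omega^m$ over $R$. Sections, including rational sections over $\FF$, are determined by their expansions at $\infty$.

\subsection{The special fiber}

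The main point is a comparison at the supersingular points.

\begin{lem}\label{ss}
The map $\Psi_k$ is a bijection from the depleted meromorphic forms over $\FF$ of weight $k+p(m-1)$ on $\Gamma_1(N)$ onto the $\Gamma_1(N)$-invariant rational sections of $V_k\otimes\omega^m$ on $\bX$. A form is regular at all supersingular points if and only if its image is.
\end{lem}

\begin{proof}
If $u\neq u'$ are auxiliary, then $\Gamma_1(Nu)$ and $\Gamma_1(Nu')$ generate $\Gamma_1(N)$. So it suffices to prove the lemma at level $\Gamma_1(Nu)$, for each auxiliary $u$.

For $1\leq i\leq p-1$, expand $(p+1)i-(k-1)=a(i)+p\,b(i)$ in base $p$. Explicitly,
\[
(a(i),b(i))=\begin{cases}(i-k+1,\ i)&\text{if }i\geq k-1,\\ (p+i-k+1,\ i-1)&\text{if }i<k-1.\end{cases}
\]
The $a(i)$ are distinct. Put $m_i=1+a(i)+b(i)$. The two ranges contribute $p(p-k+1)$ and $p(k-2)$ to $\sum m_i$, so $\sum m_i=p(p-1)$.

The form $g_i=A^{a(i)}\Theta^i\vartheta$ is depleted. Its weight is
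\[
a(i)(p-1)+1+i(p+1)=k+p(m_i-1).
\]
By \eqref{katz}, it vanishes to order exactly $a(i)$ at each supersingular point. Let $G_i$ be the reduction of the projection of $G_{a(i),b(i)}$ to $V_k$. It has weight $m_i$, and Lemma~\ref{theta} gives
\[
G_i=\sum_{c\in\FF_p^\times}c^i\,\vartheta[c]\,\varepsilon_c=\Psi_k(g_i).
\]

\emph{The $g_i$ are a basis on the scalar side.} The meromorphic forms of a given weight have dimension $p$ over the field of functions $h(q^p)$. The depleted ones form a proper subspace. In a sum $\sum_ih_i(q^p)g_i$, the nonzero terms have distinct orders mod $p$ at each supersingular point. Hence every depleted form $g$ of weight $k+p(m-1)$ is uniquely such a sum, with $h_i$ meromorphic of weight $m-m_i$. Since $0\leq a(i)<p$, the form $g$ is regular at the supersingular points if and only if all the $h_i$ are.

\emph{The $G_i$ are a basis on the vector side.} Their determinant is a scalar form $\delta$ of weight $p(p-1)$. Its expansion is a nonzero constant times $\prod_{c\neq0}\vartheta[c]$. Thus, up to a nonzero constant,
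\[
\delta(q^p)=\prod_{c\in\FF_p^\times}\ \sum_{i=1}^{p-1}c^{-i}\,\theta^i\vartheta .
\]
Expand the product. The monomial $(\theta^{p-1}\vartheta)^{p-1}$ has coefficient $1$, and it is the expansion of a form of weight $p^2(p-1)$. Every other monomial that occurs is the expansion of a form of smaller weight. That weight is divisible by $p-1$, because the product is invariant under $c\mapsto tc$. So, as a form of weight $p^2(p-1)$,
\[
\delta(q^p)\equiv(\Theta^{p-1}\vartheta)^{p-1}\pmod A .
\]
By \eqref{katz}, $\delta$ has no supersingular zero. Hence every rational section of $V_k\otimes\omega^m$ of level $\Gamma_1(Nu)$ is uniquely a sum $\sum h_iG_i$. It is regular at the supersingular points if and only if all the $h_i$ are.

The lemma follows, since $\Psi_k\big(\sum h_i(q^p)g_i\big)=\sum h_iG_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
(1) By Lemma~\ref{ss}, we only have to compare regularity away from the supersingular points. There, a rational section of $V_k\otimes\omega^m$ is regular if and only if its components are regular on $I^\circ$. Away from the cusps, this follows from Proposition~\ref{bundle}(1) and the faithful flatness of $I\to\bX$. At the cusps, it follows from $0\leq n_\lambda<p$.

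The components of $\Psi_k(g)$ in the basis $\varepsilon_c$ are the series $g[c]$. For depleted $g$ we have
\[
g[c]=-\sum_{i=1}^{p-1}c^{-i}(\theta^ig)(q^{1/p}),\qquad g(q^{1/p})=\sum_{c\neq0}g[c].
\]
By \eqref{igusa}, all the $g[c]$ are regular on $I^\circ$ if and only if $g$ is regular away from the supersingular points.

(2) Choose $\epsilon\in D$ of norm $-1$, and let $C$ be the divisor of cusps. The pairing $\sum_\lambda F_\lambda F'_{\epsilon\lambda}$ is $\rho$-invariant. By Proposition~\ref{bundle}, it embeds $V_k^\vee(-C)$ in $V_{p+3-k}$ on $\bX$. Now use Serre duality and $\Omega^1_{\bX}=\omega^2(-C)$, noting that $p\nmid|\GL_2(\ZZ/M)|$. We find that $H^1(\bX,V_k\otimes\omega^m)^{\Gamma_1(N)}$ is dual to a subspace of $M_{2-m}(V_{p+3-k},\FF)$. By (1), that space consists of forms of weight at most $p+1-2p<0$, so it vanishes. The invariant part of $H^1$ over $W$ then vanishes by Nakayama's lemma, and invariant sections lift.

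(3) This is immediate on $q$-expansions.
\end{proof}

\begin{rmk}\label{sym}
The isometry $\lambda\mapsto\lambda^p$ exchanges $V_k$ and $V_{p+3-k}$. This recovers the symmetry $a_k=a_{p+3-k}$. The two ranges of $i$ in Lemma~\ref{ss} are the two rising segments of a non-ordinary theta cycle.
\end{rmk}

\section{The arithmetic Chern character}\label{sec:chern}

Give $\tV$ the flat metric for which the $e_\lambda$ are orthonormal. It is invariant under $\GL_2(\ZZ/Mp)$. Let $V^\pm$ and $\tV^\pm$ be the eigenbundles of $e_\lambda\mapsto e_{-\lambda}$. Their ranks are $r_\pm=(p^2\pm1)/2$.

The wedge of the $e_\lambda$ is invariant under $\SL_2(\FF_p)$, so it generates $\det\tV$. Thus $\cone(\tV)=0$. In the same way, $\det\tV^\pm$ has a generator of constant norm $2^{O(p^2)}$.

\subsection{Relation with the torsion subscheme}

Let $\cA\subset\cO_Y^{\,\FF_p^2}$ be the sheaf of functions on $E[p]$, embedded by evaluation at the points $P_v$. We give it the standard metric. Choose an $\FF_p$-basis of $D$. Then $(\cA^\vee)^{\otimes2}$ is the sheaf of distributions on $E[p]\otimes D$. Over $\ZZ[1/p]$, it has a basis of Dirac masses $\delta_v$, for $v\in D^2$.

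For $v=(\beta,\alpha)\in D^2$, define the Heisenberg operator
\[
\mathsf H(v)e_\lambda=e\big(B(\beta,\lambda+\alpha/2)\big)\,e_{\lambda+\alpha}.
\]
These operators are unitary. They form an orthogonal basis of the matrix algebra, and each has Hilbert--Schmidt norm $p$.

\begin{prop}\label{end}
The map $\delta_v\mapsto\mathsf H(v)$ is an isomorphism $(\cA^\vee)^{\otimes2}\cong\End\tV$.
\end{prop}

\begin{proof}
It is an isomorphism over $\ZZ[1/p]$ by Fourier inversion. Checking on $S$ and $T$ gives $\rho(\gamma)\mathsf H(v)\rho(\gamma)^{-1}=\mathsf H(\gamma v)$. This matches the transformation law of the torsion points, since $P_{\gamma v}(\gamma\tau)$ corresponds to $P_v(\tau)$. The automorphism $\zeta_p\mapsto\zeta_p^t$ replaces $(\beta,\alpha)$ by $(t\beta,\alpha)$ on both sides. So the map is $\GL_2(\FF_p)$-equivariant.

It therefore suffices to compare the two lattices along $\infty$. There $E[p]=\mu_p\times\ZZ/p$, and $P_{(\beta,\alpha)}=\zeta_p^\beta q^{-\alpha/p}$. The characters of $\mu_p\otimes D$ are a basis of its coordinate ring. Hence the distributions have the basis
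\[
p^{-2}\sum_{\beta\in D}e(-B(\beta,\lambda))\,\delta_{(\beta,\alpha)}\qquad(\lambda,\alpha\in D).
\]
This element maps to the matrix unit that sends $e_{\lambda-\alpha/2}$ to $e_{\lambda+\alpha/2}$. By Proposition~\ref{bundle}(1), these matrix units are a basis of $\End\tV$.
\end{proof}

Let $\cA^\pm$ be the even and odd functions in $\cA$. Their ranks are also $r_\pm$.

\begin{lem}\label{torsion}
We have $\ch_2(\cA^\pm)=\deg\pi\cdot\big(-\frac1{24}d_Mp^2\log p+O(p\log p)\big)$.
\end{lem}

\begin{proof}
Enumerate $\FF_p^2$ as $v_1,v_2,\dots$. Filter $\cA$ by the ideals of the divisors $[P_{v_1}]+\dots+[P_{v_i}]$. Evaluation at $P_{v_i}$ identifies the $i$-th graded piece with $\cO(-\sum_{j<i}Z_{v_i-v_j})$, with the trivial metric. Over $\CC$ the filtration is orthogonally split. Hence
\[
2\,\ch_2(\cA)=\sum_i\Big(\sum_{j<i}Z_{v_i-v_j}\Big)^2 .
\]
By \eqref{inters}, each pair of points contributes $-p\sigma$. Each collinear triple contributes $-2p\sigma$, and each noncollinear triple contributes $2\sigma$. The numbers of these are $p^2(p^2-1)$ times $\frac12$, $\frac{p-2}6$ and $\frac{p^2-p}6$, respectively. Since $\deg\pi=(p^2-1)(p^2-p)$, we get
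\[
\ch_2(\cA)=-\frac{\sigma p^3(p^2-1)}{12}=-\deg\pi\cdot\frac{d_Mp^2\log p}{12}.
\]

Now use an enumeration $0,w_1,-w_1,w_2,-w_2,\dots$. Put $S_i=\sum_wZ_{w_i-w}$, where $w$ runs over the predecessors of $w_i$. The graded pieces at $w_i$ and $-w_i$ are $\cO(-S_i)$ and $\cO(-S_i-Z_{w_i})$. Together they form a subquotient of rank two that is stable under $[-1]$.

Evaluation at $P_{w_i}$ identifies the corresponding graded pieces of $\cA^\pm$ with ideals $J_i^\pm$. These ideals are trivial over $\ZZ[1/p]$. Over $\ZZ[1/2]$ they are the images of the two eigenlines of the subquotient. So they are invertible, with sum $\cO(-S_i)$ and product $\cO(-2S_i-Z_{w_i})$. Over each prime of $\ZZ[\zeta_M]$ above $p$, the support of $Z_{w_i}$ is irreducible. Therefore one of the two ideals is $\cO(-S_i)$ there, and the other is $\cO(-S_i-Z_{w_i})$.

It follows that $\ch_2(\cA^+)+\ch_2(\cA^-)=\ch_2(\cA)$. The sum $S_i$ has at most $p^2$ terms, and at most $p$ of them equal $Z_{w_i}$. By \eqref{inters}, which holds prime by prime, each $i$ contributes $O(p^2\sigma)$ to $\ch_2(\cA^+)-\ch_2(\cA^-)$. This difference is thus $O(p^4\sigma)=O(\deg\pi\cdot p\log p)$.
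\end{proof}

\begin{lem}\label{compare}
We have $\ch_2(\tV^\pm)=\ch_2(\cA^\pm)$.
\end{lem}

\begin{proof}
Each of $\cone(\tV^\pm)$ and $\cone(\cA^\pm)$ is represented by a constant Green function and an $\SL_2(\FF_p)$-invariant divisor in characteristic $p$. Such a divisor is a rational combination of fibers. So all products of these classes vanish, and scaling a metric by a constant does not change $\ch_2$.

The isomorphism of Proposition~\ref{end} carries $[-1]$ to conjugation by $e_\lambda\mapsto e_{-\lambda}$. Over $\ZZ[1/2]$, it therefore gives isomorphisms
\begin{align*}
(\cA^{+\vee})^{\otimes2}\oplus(\cA^{-\vee})^{\otimes2}&\cong\End\tV^+\oplus\End\tV^-,\\
(\cA^{+\vee}\otimes\cA^{-\vee})^{\oplus2}&\cong(\tV^+\otimes\tV^{-\vee})\oplus(\tV^-\otimes\tV^{+\vee}).
\end{align*}
These are isometries up to the factor $p$. Over $\ZZ[1/p]$, all these bundles and maps are pulled back from $\operatorname{Spec}\ZZ[\zeta_p]$, where $\ch_2$ vanishes. By Lemma~\ref{local}, the discrepancy at $2$ does not affect $\ch_2$.

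Put $x_\pm=\ch_2(\tV^\pm)-\ch_2(\cA^\pm)$. We obtain $r_+x_++r_-x_-=0$ and $r_-x_++r_+x_-=0$. Since $r_+>r_->0$, both $x_+$ and $x_-$ vanish.
\end{proof}

\subsection{The contribution of the cusps}

The flat metric on $V$ degenerates at the cusps, so we modify it. Fix disjoint discs around the cusps of $X(\CC)$, with coordinate $t=q^{1/M}$. Fix a function $\varphi\geq0$ that is compactly supported in these discs, smooth away from the cusps, and equal to $-\log|t|$ near them. We make these choices independently of $p$ and invariantly under $\GL_2(\ZZ/M)$.

On each disc, multiply the norm of $e_\lambda$ by $\exp(n_\lambda\varphi/p)$. The basis $t^{n_\lambda/p}e_\lambda$ becomes orthonormal near the cusp, so this defines a smooth metric on $V$. It has the following property, as do its restrictions to $V^\pm$.
\begin{equation}\label{bounded}
\parbox{0.85\textwidth}{On each disc of a fixed finite cover of $X(\CC)$, the bundle is an orthogonal sum of trivial holomorphic line bundles. The logarithms of their metrics lie in a bounded subset of $C^\infty$ that is independent of $p$.}
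\end{equation}

\begin{prop}\label{chern}
We have $\ch_2(V^\pm)=-\frac1{24}d_Mp^2\log p+O(p^2)$ and $\ch_2(V)=-\frac1{12}d_Mp^2\log p+O(p^2)$. The product of $\cone(V^\pm)$ or $\cone(V)$ with any fixed class is $O(p^2)$.
\end{prop}

\begin{proof}
For a cusp $c$ of $X$, let $\hat c$ be the class of $\cO(c)$ with $\|1\|=e^{-\varphi}$ on the discs around $c$, and $\|1\|=1$ elsewhere. For a cusp $c'$ of $Y$, define $\hat c'$ in the same way, using $\varphi/p$. Distinct cusps give orthogonal classes, and $\pi^*\hat c=p\sum_{c'\mid c}\hat c'$.

Apply Lemma~\ref{local} at one cusp of $Y$ after another, using Proposition~\ref{bundle}(2) and its translates. This gives
\[
\ch(\pi^*V)-\ch(\tV)=\sum_{c'}\sum_\lambda\big(\exp(-n_\lambda\hat c')-1\big).
\]
The right side is the pullback of
\[
-\sum_\lambda\frac{n_\lambda}p\sum_c\hat c+\frac12\sum_\lambda\Big(\frac{n_\lambda}p\Big)^2\sum_c\hat c^{\,2}.
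\]
This is a combination of fixed classes with coefficients $O(p^2)$. The same holds for $V^\pm$, since $n_\lambda=n_{-\lambda}$. Lemma~\ref{local} at the prime $2$ also gives $\ch_2(\tV)=\ch_2(\tV^+)+\ch_2(\tV^-)$. Now apply Lemmas~\ref{torsion} and \ref{compare}, the description of $\det\tV$ and $\det\tV^\pm$, and the projection formula.
\end{proof}

\begin{lem}\label{slopes}
Fix a number field $L$ and a point $x\colon\operatorname{Spec}\cO_L\to X$. Let $\Lambda$ be a euclidean lattice with an injective homomorphism to $x^*V$, of norm $O(1)$ at each complex embedding of $L$. Then $\adeg\Lambda\leq O(p^2)$.
\end{lem}

\begin{proof}
We first bound the normalized maximal slope of $x^*V$. After enlarging $L$, lift $x$ to a point $y$ of $Y$.

Suppose that $x$ is not a cusp. Then the inclusion $x^*V\subset y^*\tV$ has norm at most $1$, and $y^*\tV$ has degree $0$. By Proposition~\ref{end}, the operators $\mathsf H(v)$ are isometric automorphisms of $y^*\tV$. They act absolutely irreducibly, and they preserve the Harder--Narasimhan filtration. So $y^*\tV$ is semistable, as in \cite{Bost}, and $\mu_{\max}(x^*V)\leq0$.

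If $x$ is a cusp $c$, then $x^*V$ is an orthogonal sum of line bundles. Their normalized degrees are $-n_\lambda/p$ times that of $x^*\hat c$. So $\mu_{\max}(x^*V)\leq O(1)$ in both cases.

After extension of scalars, $\Lambda$ embeds with norm $O(1)$ in the direct sum of the $[L:\QQ]$ conjugates of $x^*V$, where $L$ is the original field. The slope inequality \cite[Appendix A]{Bost} gives $\adeg\Lambda\leq O(\rk\Lambda)$. Finally, $\rk\Lambda\leq[L:\QQ]p^2$.
\end{proof}

\section{Applications to $U_p$ and to Galois representations}\label{sec:appl}

Let $H\subset\GL_2(\ZZ/M)$ be the group of matrices with bottom row congruent to $(0,1)$ mod $N$. Its determinant is surjective, it meets $\SL_2(\ZZ/M)$ in the image of $\Gamma_1(N)$, and $d_M=|H|\,d$. Put
\[
(\overline H,\cE)=\begin{cases}(H,\ V\otimes\omega)&\text{if }N\geq3,\\ (H/\{\pm1\},\ V^-\otimes\omega)&\text{if }N\leq2,\end{cases}
\qquad n=|\overline H| .
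\]
The element $-1$ acts on $V^\pm\otimes\omega$ by $\mp1$. So $\overline H$ acts faithfully on $X$, and $\cE$ is $\overline H$-equivariant. By Theorem~\ref{thmA},
\begin{equation}\label{adef}
a:=\dim H^0(X_{\FF_p},\cE)^{\overline H}\ \geq\ \sum_{k=2}^{p+1}a_k .
\end{equation}
We fix a smooth invariant metric on $\omega$ and an invariant K\"ahler metric on $X(\CC)$.

\subsection{Two archimedean estimates}

\begin{prop}\label{lower}
Fix $m\geq2$. Then $H^1(X,\cE\otimes\omega^m)$ is finite, and
\[
\adeg H^0(X,\cE\otimes\omega^m)-\log\#H^1(X,\cE\otimes\omega^m)\ \geq\ -\frac{n\,d\,p^2\log p}{12}-O(p^2).
\]
\end{prop}

\begin{proof}
Over $\CC$, the group $H^1$ is dual to a space of holomorphic forms of weight $1-m<0$, so it vanishes. By Proposition~\ref{chern}, the right side of \eqref{ARR} for $\cE\otimes\omega^m$ is $-\frac1{12}ndp^2\log p+O(p^2)$. It remains to show that $\zeta'(0)\geq-O(p^2)$.

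Let $Z(t)$ be the trace of $\exp(-t\bar\partial^*\bar\partial)$. By \eqref{bounded}, the usual parametrix for the heat kernel and its error terms \cite[Chapter 2]{BGV} are bounded in operator norm, independently of $p$. Hence
\[
Z(t)=b_{-1}t^{-1}+b_0+O(p^2t)\quad(0<t\leq1),\qquad b_{-1},b_0=O(p^2).
\]
In particular, the dimension $h^0$ of the kernel is at most $Z(1)=O(p^2)$. With $\gamma_0$ Euler's constant,
\[
\zeta'(0)=\int_1^\infty(Z(t)-h^0)\frac{dt}t+\int_0^1\Big(Z(t)-\frac{b_{-1}}t-b_0\Big)\frac{dt}t-b_{-1}+\gamma_0(b_0-h^0).
\]
The first integral is nonnegative, and the other terms are $O(p^2)$.
\end{proof}

\begin{lem}\label{wtone}
We have $h:=\dim H^0(X_\QQ,\cE)^{\overline H}=O(p^2/\log p)$.
\end{lem}

\begin{proof}
The number $h$ is the dimension of the space of complex forms of type $\rho$ and weight one on $\Gamma_1(N)$. Put $l=Np$. By the bounds on the constituents of $\rho$, we have $h\ll p^{-1}\dim M_1(\Gamma(l),\CC)$. There are $O(l^2)$ cusps, so it suffices to show that $\dim S_1(\Gamma(l))\ll l^3/\log l$. We recall the standard limit multiplicity argument.

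Let $(f_i)$ be an orthonormal basis of $S_1(\Gamma(l))$, and put $K(\tau)=y\sum|f_i(\tau)|^2$, where $\tau=x+iy$. The function $K$ is $\SL_2(\ZZ)$-invariant. Its value at $\tau$ is the maximum of $y|f(\tau)|^2$ over unit vectors $f$. We must show that its integral over the standard fundamental domain of $\SL_2(\ZZ)$ is $O(1/\log l)$.

Suppose that $y\leq\sqrt l$. A nontrivial element of $\Gamma(l)$ has an entry of size at least $l-1$, so it moves $\tau$ by at least $\log l-O(1)$. Thus the ball of radius $R=\frac13\log l$ about $\tau$ embeds in the quotient for large $l$. The mean value inequality gives
\[
K(\tau)^{-1}\geq2\pi\int_0^R\frac{\sinh r}{\cosh^2(r/2)}\,dr\gg\log l .
\]

For the remaining region, write $f_i=\sum_{\nu\geq1}c_i(\nu)q^{\nu/l}$. The strip $0\leq x<l$, $y>1$ embeds in the quotient. So, for each $\nu$,
\[
l\sum_i|c_i(\nu)|^2\int_1^\infty e^{-4\pi\nu y/l}\,\frac{dy}y\leq1 .
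\]
Hence the integral of $K$ over $0\leq x<1$, $y>\sqrt l$ is at most $l^{-1}\sum_\nu e^{-4\pi\nu(\sqrt l-1)/l}\ll l^{-1/2}$.
\end{proof}

\subsection{The corank of $U_p$}

The idea is that weight one forms mod $p$ allow us to enlarge the lattice of Proposition~\ref{lower}, while Lemma~\ref{slopes} limits how large it can become.

\begin{proof}[Proof of Theorem~\ref{thmB}]
\emph{Step 1: choices independent of $p$.} The group $\overline H$ acts faithfully on $X$. So there are an even $m\geq2$ and sections $s_1,\dots,s_n\in H^0(X,\omega^m)$ with $\det(\gamma s_i)_{\gamma\in\overline H,\,i}\neq0$. Let $\cF=\omega^m\otimes\ZZ[\overline H]$, with the diagonal action. The invariant sections $\sum_\gamma\gamma s_i\otimes[\gamma]$ define an injection $\cO_X^n\to\cF$.

Let $\cF_0\subset\cF$ be the preimage of the $\ZZ$-torsion of the cokernel. Then $\cF/\cF_0$ is finite and flat over $\ZZ$. Choose a chain of subsheaves
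\[
\cF=\cF_t\supset\dots\supset\cF_0\supset\dots\supset\cF_{-t'}
\]
with the following properties. Each $\cF/\cF_i$ is flat over $\ZZ$. Each $\cF_i/\cF_{i-1}$ has length one on $X_\QQ$. Finally, $\cF_{-t'}=\cO(-D_0)^n$ on $X_\QQ$, for an effective divisor $D_0$ of degree greater than $d_M$.

Each $\cF_i/\cF_{i-1}$ then embeds in $x_{i*}\cO_{L_i}$, for a fixed point $x_i\colon\operatorname{Spec}\cO_{L_i}\to X$. Also $H^0(\cE\otimes\cF_{-t'})=0$, because the components of a section are weight one forms on $Y$ with too many zeros. We assume that $p$ is so large that $\det(\gamma s_i)$ is nonzero on each component of $X_{\FF_p}$.

\emph{Step 2: enlarging the lattice.} Let $\Lambda=H^0(X,\cE\otimes\omega^m)$ and $H^1=H^1(X,\cE\otimes\omega^m)$. The map $F\mapsto\sum\gamma F\otimes[\gamma]$ identifies $\Lambda$ with $H^0(\cE\otimes\cF)^{\overline H}$.

The sections $\sum s_iF_i$ with $F_i\in H^0(X_{\FF_p},\cE)^{\overline H}$ form a subspace $\Sigma$ of $H^0(X_{\FF_p},\cE\otimes\omega^m)$. It has dimension $na$. The subspace $\Lambda/p\Lambda$ has codimension $\dim H^1[p]$. Put
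\[
\Lambda^+=\{F/p:\ F\in\Lambda,\ F\bmod p\in\Sigma\}.
\]
Then $[\Lambda^+:\Lambda]\geq p^{na}/\#H^1$. By Proposition~\ref{lower},
\begin{equation}\label{low}
\adeg\Lambda^+\geq na\log p-\frac{n\,d\,p^2\log p}{12}-O(p^2).
\end{equation}

\emph{Step 3: an upper bound.} The elements of $\Sigma$ map to zero in $\cE\otimes(\cF/\cF_0)\otimes\FF_p$. So the image of $\Lambda^+$ in $H^0(\cE\otimes\cF/\cF_0)_\QQ$ is integral. Put $\Lambda_i^+=\Lambda^+\cap H^0(\cE\otimes\cF_i)_\QQ$. For $i>0$, the quotient $\Lambda_i^+/\Lambda_{i-1}^+$ embeds in $x_i^*\cE$. For $i\leq0$, the same holds for $p\Lambda_i^+/p\Lambda_{i-1}^+$, since $p\Lambda^+\subset\Lambda$.

In the frames of \eqref{bounded}, these embeddings are fixed linear combinations of Taylor coefficients at fixed points, taken componentwise. By Cauchy's estimates, they have norm $O(1)$ for the quotient $L^2$-norms. Lemma~\ref{slopes} applies to each of the finitely many graded pieces, as the twist by $x_i^*\omega$ is fixed. The lattice $\Lambda_0^+$ has rank $nh$. Therefore
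\begin{equation}\label{up}
\adeg\Lambda^+\leq nh\log p+O(p^2).
\end{equation}

Comparing \eqref{low} and \eqref{up} gives $a\leq dp^2/12+h+O(p^2/\log p)$. We conclude by \eqref{adef} and Lemma~\ref{wtone}.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{corC}]
(1) By Remark~\ref{sym} and Theorem~\ref{thmB}, we have $\sum_{2\leq k\leq(p+1)/2}a_k\leq(d/24+o(1))p^2$. The total dimension in these weights is $(d/8+o(1))p^2$.

(2) The holomorphic differentials on the Igusa curve are the direct sum of the spaces of cusp forms of weights $2,\dots,p$. Over $\FF_p$, the Cartier operator acts on them as $U_p$; see \cite[\S5]{Gross} and \cite{Cais}. So the genus is $(d/2+o(1))p^2$, and the $a$-number is at most $\sum a_k$.

(3) Let $\psi$ be a fundamental character of level two, so that $\psi^{p+1}$ is the cyclotomic character on inertia. A representation as in the statement restricts to inertia as a sum of two distinct characters of level two. Choose one of them, and write it uniquely as $\psi^{(k-1)+(p+1)i}$ with $2\leq k\leq p+1$ and $i\in\ZZ/(p-1)$. Twisting by the $(-i)$-th power of the cyclotomic character gives a representation whose inertia characters are $\psi^{k-1}$ and $\psi^{p(k-1)}$. Let $b_k$ be the number of representations in the statement with these inertia characters. Then the number we want is $\frac{p-1}2\sum_kb_k$.

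Let $k\leq p$. By Serre's conjecture \cite{KW}, each representation counted by $b_k$ comes from a cuspidal eigenform in $M_k$. This form is killed by $U_p$, by Deligne's theorem \cite[Theorem 2.5]{Edixhoven}. Eigenforms with distinct eigensystems are linearly independent, so $b_k\leq a_k$. Also $b_{p+1}=b_2\leq a_2=a_{p+1}$. Theorem~\ref{thmB} now gives the bound.
\end{proof}

\end{document}
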